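# Positive closed currents that are not limits of analytic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demailly asked in 1982 whether every strongly positive closed current with admissible cohomology class, on a projective or Stein manifold, is a limit of effective analytic cycles. Babaee–Huh and Adiprasito–Babaee found counterexamples on specially constructed toric varieties. We show that approximation fails on every Kähler manifold of dimension $n$, including $\mathbb P^n$ and $\mathbb C^n$, in every bidimension $(p,p)$ with $2\le p\le n-2$. The counterexamples are smooth forms, and the obstruction is local.

The proof has two ingredients: (i) a stable version of the Schur rigidity of planes in $\mathrm{Gr}(2,4)$, with constants independent of degree and singularities; and (ii) an explicit closed form that satisfies the Schur system without being rigid.

## 1. Introduction

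### 1.1. Motivation

Let $X$ be a complex manifold of dimension $n$. Integration over a $p$-dimensional analytic subvariety $Y$ defines a closed, strongly positive current $[Y]$. Both properties pass to weak limits of effective cycles $\sum c_j[Y_j]$, $c_j\ge 0$. Demailly [D1] asked for the converse when $X$ is projective or Stein: is every closed, strongly positive current such a limit, provided its cohomology class permits it? For projective $X$ the class is required to lie in the real span of the rational $(n-p,n-p)$-classes. He showed that an affirmative answer would imply the Hodge conjecture.

Consider $X=\mathbb P^n$ or $X=\mathbb C^n$, where there is no condition on the class. The powers of the Fubini–Study form are limits of cycles, since they are averages of linear subspaces. For $p=n-1$ every closed positive current is a limit of divisors, by work of Lelong and Demailly [L, D1]. The question is whether this persists in higher codimension, for instance for surfaces in $\mathbb P^4$.

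Throughout, analytic subsets are closed and of pure dimension, and $q=n-p$.

### 1.2. History

The first counterexample came from tropical geometry.

**Theorem** (Babaee–Huh [BH]). *There is a smooth projective toric fourfold carrying a closed, strongly positive current of bidimension $(2,2)$, with integral class, that is not a weak limit of effective cycles.*

Adiprasito and Babaee [AB] extended this to all dimensions and codimensions at least two. In both papers the variety is built to fit the current. The Babaee–Huh current is extremal, and its cohomology class violates the Hodge index theorem. No such violation is possible on $\mathbb P^n$, where every positive class is proportional to that of a linear subspace. We know of no earlier counterexample on $\mathbb P^n$ or $\mathbb C^n$.

Our method comes from a different subject. Let $X_w$ be a Schubert variety in a compact Hermitian symmetric space. A variety homologous to a multiple of $X_w$ has zero integral against certain positive invariant forms of Kostant [K]. By positivity, those forms vanish on each of its tangent spaces. The resulting first-order equation is the *Schur system* of Walters [W] and Bryant [B]. Hong [H] showed that for most smooth $X_w$ its only solutions are translates of $X_w$. Robles and The [RT] extended this to singular $X_w$. They describe the tangent space by a grading element, and use a Laplacian to remove the obstructions to rigidity.

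A closed positive current can also satisfy the Schur system, and for currents the system is linear. This suggests the following principle:

> *if Schur rigidity survives weak limits, then a non-rigid current solving the Schur system cannot be a limit of cycles.*

### 1.3. Strategy

We use the simplest rigid system, that of a plane in $\mathrm{Gr}(2,4)$. In an affine chart its solutions are the planes $\zeta=\lambda z+\mu$, with $z,\zeta,\mu\in\mathbb C^2$ and scalar slope $\lambda$. The system is the zero locus of a form $\Omega$ that is nonnegative on complex planes. Its rigidity is already contained in [W, B, H, RT].

The main difficulty is that approximating cycles satisfy the system only on average. Their degrees are unbounded, and nothing controls their curvature, topology or singularities. So the equation cannot be differentiated, as it is in [RT].

We keep the outline of [RT] and change the Laplacian. The grading element and its conjugates give three closed $(1,1)$-forms. On a surface $Y$, the traces of these forms record the slope. We replace the traces by harmonic representatives, now for the Laplacian of $Y$ itself, and prove that these are nearly constant when $\int_Y\Omega$ is small. No curvature term appears in the estimate.

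Two steps have precedents. Lemma 4.3 is a local version of the computation behind the Hodge index theorem. The use of a harmonic replacement that lies near a sphere, in Lemma 4.4, follows the geometric rigidity estimate of Friesecke, James and Müller [FJM].

### 1.4. Contents

The principal result is Theorem 6.1. For $2\le p\le n-2$, every Kähler manifold $(X,\omega)$ carries a smooth, strictly strongly positive form, cohomologous to $\omega^q$, that is not a limit of effective cycles. If $X$ is compact, then a Baire generic current in this class is not such a limit on any open set.

Section 2 fixes notation and Section 3 describes the Schur system. Its stability is Theorem 4.1. In Section 5 we construct the non-rigid current, together with a test form that separates it from all analytic sets in a ball (Theorem 5.6). Section 6 transplants this local example to $X$.

One case is left open. The method says nothing about bidimension $(1,1)$ when $n\ge3$, because a $(1,1)$-form on a curve has no trace-free part.

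## 2. Positive currents

### 2.1. Notation

Write $dd^c=\frac i2\partial\bar\partial$. In any complex Euclidean space, $B_r$ is the open ball of radius $r$ about the origin and $\omega_0=dd^c|x|^2$.

A real $(q,q)$-covector is *strongly positive* if it is a nonnegative combination of products $i\ell_1\wedge\bar\ell_1\wedge\dots\wedge i\ell_q\wedge\bar\ell_q$, with $\ell_j$ of type $(1,0)$. These covectors form a closed convex cone with nonempty interior. We write $\gamma\ge\gamma'$ when $\gamma-\gamma'$ lies in the cone. A smooth form is *strictly* strongly positive if all its values lie in the interior.

Products of semipositive $(1,1)$-forms are strongly positive. If $\theta$ is positive definite, then $\theta^q$ is an interior point, as one sees by averaging any interior point over the unitary group of $\theta$. For strongly positive currents see [D2, Chapter III]. Strong positivity is the most restrictive of the usual notions, so our examples serve for the others as well.

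Integrals over an analytic set are taken over its regular locus. By Lelong's theorem they converge for bounded forms of compact support.

### 2.2. Approximation

**Definition 2.1.** Let $U\subset X$ be open. A current of bidimension $(p,p)$ is *approximable on $U$* if its restriction lies in the weak closure of the effective analytic $p$-cycles of $U$. A *barrier on $U$* is a smooth real $(p,p)$-form $\Phi$, compactly supported in $U$, such that $\int_Y\Phi\ge0$ for every $p$-dimensional analytic subset $Y\subset U$.

A barrier on $U$ is also a barrier on every larger open set. A current that is negative on a barrier on $U$ is not approximable on $U$.

### 2.3. Forms on a surface

Let $(E,\omega)$ be a Hermitian vector space of dimension two. A real $(1,1)$-form $\gamma$ with eigenvalues $\gamma_1,\gamma_2$ decomposes as
$$\gamma=a(\gamma)\,\omega+\gamma^\circ,\qquad a(\gamma)=\tfrac12(\gamma_1+\gamma_2).$$
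Give the trace-free forms the Euclidean norm $|\gamma^\circ|=\frac12|\gamma_1-\gamma_2|$. Polarizing $\gamma^2=\gamma_1\gamma_2\,\omega^2$ gives
$$\gamma\wedge\gamma'=\big(a(\gamma)a(\gamma')-\langle\gamma^\circ,\gamma'^\circ\rangle\big)\,\omega^2. \tag{2.2}$$

## 3. The Schur system

### 3.1. Grading elements

Fix $N\ge4$ and write $x=(z,\zeta,y)\in\mathbb C^2\times\mathbb C^2\times\mathbb C^{N-4}$. Define Hermitian operators
$$A_1x=(z,-\zeta,0),\qquad A_2x=(\zeta,z,0),\qquad A_3x=(-i\zeta,iz,0).$$
They are traceless and satisfy $A_jA_k+A_kA_j=2\delta_{jk}P$, where $Px=(z,\zeta,0)$. So for a unit vector $s\in\mathbb R^3$, the operator $A_s=\sum s_kA_k$ has norm one, and its $(+1)$-eigenspace $E_s$ has dimension two. For $\lambda\in\mathbb R$, the plane
$$E(\lambda):=\{\zeta=\lambda z,\ y=0\}$$
is $E_s$ with $s=(1-\lambda^2,2\lambda,0)/(1+\lambda^2)$.

Set $\beta_k=dd^c\langle A_kx,x\rangle$. These are closed real $(1,1)$-forms, and
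$$-\omega_0\le \textstyle\sum s_k\beta_k\le\omega_0\qquad\text{for } |s|=1. \tag{3.1}$$

### 3.2. Definition

Define
$$\Omega:=\omega_0^2-\beta_1^2-\beta_2^2-\beta_3^2 .$$
Given a complex two-plane $E\subset\mathbb C^N$, decompose $\beta_k|_E=m_k\,\omega_0+\varepsilon_k$ as in Section 2.3. Put $m=(m_1,m_2,m_3)$ and $|\varepsilon|^2=\sum|\varepsilon_k|^2$.

**Lemma 3.2.** *For every complex two-plane $E$:*

(a) *$|m|\le1$ and $\Omega|_E=(1-|m|^2+|\varepsilon|^2)\,\omega_0^2\ge0$;*

(b) *$\Omega|_E=0$ if and only if $E=E_s$ for some $s$;*

(c) *$m_1=1$ if and only if $E=E(0)$.*

*Proof.* Part (a) follows from (3.1) and (2.2).

If $s\cdot m=1$ for a unit vector $s$, then $A_s\le1$ forces $E\subset E_s$. This gives the forward implications in (b) and (c). Conversely, for $u,v\in E_s$,
$$\langle A_ku,v\rangle=\tfrac12\langle(A_kA_s+A_sA_k)u,v\rangle=s_k\langle u,v\rangle .$$
Hence $m=s$ and $\varepsilon=0$ on $E_s$. $\square$

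*Remark.* Here is the dictionary with [RT]; it is not needed for the proofs. When $N=4$, the space $\mathbb C^2\otimes\mathbb C^2$ is the tangent space $\mathfrak g_{-1}$ of $\mathrm{Gr}(2,4)$. The plane $E(0)$ is the tangent space $\mathfrak n_w$ of a Schubert plane, and $A_1=1+2Z_w$ for the associated grading element $Z_w$.

In Kostant's decomposition $\bigwedge^2\mathfrak g_{-1}=\mathbf I_w\oplus\mathbf I_{w'}$, the operator $\sum A_k\otimes A_k$ has eigenvalues $1$ and $-3$. Therefore $\Omega|_E=4|\xi'|^2\omega_0^2$, where $\xi'$ is the $\mathbf I_{w'}$-component of a unit Plücker vector of $E$. Thus $\Omega=0$ is the Schur system, and Lemma 3.2(b) is the equality $B_w=R_w$ of [RT].

## 4. Stability of the Schur system

On the regular locus of an analytic surface $Y$, we regard $m$ as a function of the tangent plane. The next theorem says that when $Y$ nearly solves the Schur system, the part of $Y$ selected by a condition on the slope is nearly closed.

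**Theorem 4.1.** *Let $\eta$ be a smooth real $3$-form with compact support in $B_3\subset\mathbb C^N$. Let $G:\mathbb R\to[0,1]$ be smooth with bounded derivative. There is a constant $C=C(\eta,G)$ such that every analytic surface $Y\subset B_4$ satisfies*
$$\Big|\int_YG(m_1)\,d\eta\Big|\le C\,V^{3/4}D^{1/4},\qquad V=\int_{Y\cap B_3}\omega_0^2,\quad D=\int_{Y\cap B_3}\Omega. \tag{4.2}$$

In Sections 4.1–4.3 we prove the corresponding estimate on a smooth Kähler surface. Section 4.4 deduces the theorem. The letter $C$ denotes constants that depend only on $\eta$ and $G$.

### 4.1. The harmonic representative

Let $(M,\omega)$ be a Kähler surface of finite volume. Let $x:M\to B_3$ be a proper holomorphic map with $x^*\omega_0\le\omega$. We omit $x^*$ from the notation. Functions are integrated against $\omega^2$, and $\|\cdot\|$ is the corresponding $L^2$ norm.

Decompose $\beta_k=m_k\omega+\varepsilon_k$ with respect to $\omega$, and set
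$$V=\int_M\omega^2,\qquad D=\int_M\Big(\omega^2-\sum\beta_k^2\Big)=\int_M\big(1-|m|^2+|\varepsilon|^2\big).$$
By (3.1) we have $|m|\le1$ and $|\varepsilon_k|\le1$. In particular $0\le D\le4V$.

The operator $Lv=a(dd^cv)$ is a positive constant multiple of the Laplace–Beltrami operator. It is formally self-adjoint, and $L(v^2)=2vLv+c_0|dv|^2$ for an absolute constant $c_0>0$.

**Lemma 4.3.** *There is a smooth map $h:M\to\mathbb R^3$ with*
$$Lh=0,\qquad \|h\|^2\le V,\qquad \|m-h\|^2\le D .$$

*Proof.* Let $v$ be a smooth real function with compact support. By Stokes' theorem, $\int(dd^cv)^2=0$ and $\int\beta_k\wedge dd^cv=0$. By (2.2), these identities read
$$\|(dd^cv)^\circ\|=\|Lv\|,\qquad \int_M m_k\,Lv=\int_M\langle\varepsilon_k,(dd^cv)^\circ\rangle .$$
Consequently
$$\Big|\int_M m_k\,Lv\Big|\le\|\varepsilon_k\|\,\|Lv\| .$$

Let $\mathcal K$ be the closure of $L(C_c^\infty(M))$ in $L^2$. The last inequality says that the orthogonal projection of $m_k$ to $\mathcal K$ has norm at most $\|\varepsilon_k\|$. Let $h_k$ be the projection of $m_k$ to $\mathcal K^\perp$. By Weyl's lemma, $h_k$ is smooth and harmonic. Finally, $\|h\|^2\le\|m\|^2\le V$ and $\|m-h\|^2\le\|\varepsilon\|^2\le D$. $\square$

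### 4.2. The gradient estimate

Fix a nonnegative $\chi_0\in C_c^\infty(B_3)$ that equals one on the support of $\eta$.

**Lemma 4.4.** *We have $\int_M\chi_0\,|dh|^2\le C\,(VD)^{1/2}$.*

*Proof.* Since $x$ is proper, $\chi_0$ has compact support on $M$. Since $x$ is holomorphic, $dd^c\chi_0$ is pulled back from $B_3$. It therefore lies between $-C\omega$ and $C\omega$, and $|L\chi_0|\le C$.

Harmonicity gives $L(|h|^2-1)=c_0|dh|^2$. Hence
$$c_0\int_M\chi_0|dh|^2=\int_M(|h|^2-1)\,L\chi_0\le C\int_M\big||h|^2-1\big| .$$
By Lemma 4.3,
$$\int_M\big||h|^2-1\big|\le\|h-m\|\,\|h+m\|+\int_M(1-|m|^2)\le2(VD)^{1/2}+D .$$
The lemma follows from $D\le4V$. $\square$

*Remark.* If $D=0$, then $m=h$ and $m$ is locally constant. This recovers the rigidity of the exact system.

### 4.3. The estimate on a smooth surface

The inequality $x^*\omega_0\le\omega$ bounds the pointwise norms of $\eta$ and $d\eta$ on $M$ by $C$. Stokes' theorem, the Cauchy–Schwarz inequality and Lemma 4.4 give
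$$\Big|\int_MG(h_1)\,d\eta\Big|=\Big|\int_MG'(h_1)\,dh_1\wedge\eta\Big|\le C\,V^{1/2}(VD)^{1/4}.$$
Lemma 4.3 gives
$$\Big|\int_M\big(G(m_1)-G(h_1)\big)\,d\eta\Big|\le C\,(VD)^{1/2}.$$
Adding these, and using $D\le4V$ again, we obtain
$$\Big|\int_MG(m_1)\,d\eta\Big|\le C\,V^{3/4}D^{1/4}. \tag{4.5}$$

### 4.4. Proof of Theorem 4.1

We use Hironaka's embedded resolution for analytic sets; see [BM]. Over a relatively compact open subset of $B_4$ containing $\overline B_3$, finitely many blow-ups of the ambient space along smooth centres make the strict transform $\widetilde Y$ smooth. The induced map $x:\widetilde Y\to Y$ is proper over that subset, and is biholomorphic outside nowhere dense analytic sets.

The blow-up of a Kähler manifold along a closed submanifold is Kähler over every relatively compact open set. So there is a Kähler form $\omega'$ on a neighbourhood of the compact set $x^{-1}(\overline B_3)$.

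Apply (4.5) to $M=x^{-1}(B_3)$ with the metric $\omega_\tau=x^*\omega_0+\tau\omega'$, where $\tau>0$. The constant does not depend on $\tau$ or $Y$. As $\tau\to0$, the quantities $V$ and $D$ of Section 4.1 converge to those in (4.2). The function $m_1=\beta_1\wedge\omega_\tau/\omega_\tau^2$ converges almost everywhere to the function $m_1$ of $Y$. Since $G$ is bounded, dominated convergence yields (4.2). $\square$

## 5. A flexible current

### 5.1. Definition

For $\lambda\in\mathbb R$, define a constant form on $\mathbb C^N$ by
$$\Theta_\lambda:=\big(dd^c|\zeta-\lambda z|^2\big)^2\wedge\big(dd^c|y|^2\big)^{N-4}.$$
It is the pull-back of a positive volume form under the linear map $x\mapsto(\zeta-\lambda z,y)$, whose kernel is $E(\lambda)$. This has three consequences.

- The form $\Theta_\lambda$ is strongly positive.
- The form $g(\zeta-\lambda z)\,\Theta_\lambda$ is closed for every smooth function $g$.
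- A $(2,2)$-form $\gamma$ satisfies $\Theta_\lambda\wedge\gamma=0$ whenever $\gamma|_{E(\lambda)}=0$. In particular $\Theta_\lambda\wedge\Omega=0$.

Moreover, $\Theta_\lambda$ is a polynomial in $\lambda$ of degree at most four. Its fifth finite difference therefore vanishes:
$$\sum_{j=1,3,5}\binom5j\Theta_{20j}=\Theta_0+\sum_{j=2,4}\binom5j\Theta_{20j}. \tag{5.1}$$
This relation lets a current exchange one set of slopes for another.

Choose $\kappa\in C_c^\infty(B_1)$ on $\mathbb C^2$, with $0\le\kappa\le1$ and $\kappa=1$ near the origin. Let $e=(1,0)\in\mathbb C^2$, and write $e$ also for the point $(e,0,0)\in\mathbb C^N$. Define
$$T:=\sum_{j=1,3,5}\binom5j\big(1-\kappa(\zeta-20jz)\big)\Theta_{20j}\;-\sum_{j=2,4}\binom5j\kappa\big(\zeta-20j(z-e)\big)\Theta_{20j}. \tag{5.2}$$

**Lemma 5.3.** *The smooth form $T$ is closed, satisfies $T\wedge\Omega=0$, and is strongly positive on $\{|\zeta|<5\}$. It vanishes near $0$ and equals $\Theta_0$ near $e$.*

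*Proof.* The first two assertions hold term by term.

Suppose $|\zeta|<5$. The values of $\kappa$ in the first sum vanish unless $|z|<3/10$. Those in the second vanish unless $|z-e|<3/10$.

If $|z-e|\ge3/10$, then only the first sum is present. It is strongly positive, and it vanishes near $0$.

If $|z-e|<3/10$, then $|z|>3/10$, and (5.1) gives
$$T=\Theta_0+\sum_{j=2,4}\binom5j\Big(1-\kappa\big(\zeta-20j(z-e)\big)\Big)\Theta_{20j}.$$
This is strongly positive, and it equals $\Theta_0$ near $e$. $\square$

Near $e$, then, $T$ consists of planes parallel to $E(0)$. Continued in the direction $-e$, these planes would enter the region where $T=0$. Theorem 4.1 turns this observation into a barrier.

### 5.2. The barrier

**Proposition 5.4.** *There is a barrier $\phi$ of bidegree $(2,2)$ on $B_4\subset\mathbb C^N$ with $\int T\wedge\phi<0$.*

*Proof.* Choose a nonzero, nonnegative $\psi_0\in C_c^\infty(B_1)$, and put $\psi_1(x)=\psi_0(x-e)$. Take the support so small that $T=0$ on $\operatorname{supp}\psi_0$ and $T=\Theta_0$ on $\operatorname{supp}\psi_1$. Fix a nonnegative $\chi\in C_c^\infty(B_4)$ equal to one on $B_3$. Then fix $\delta>0$ so small that
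$$2\delta\int\chi\,T\wedge\omega_0^2<\int\psi_1\,\Theta_0\wedge\omega_0^2. \tag{5.5}$$

Regard $e$ as a constant real vector field, and define
$$f(x)=-\int_0^1\psi_0(x-\tau e)\,d\tau,\qquad \eta=f\,\iota_e(\omega_0^2).$$
Then $\eta$ has compact support in $B_2$, and $df(e)=\psi_1-\psi_0$. Since $e\in E(0)$, we have
$$d\eta|_{E(0)}=(\psi_1-\psi_0)\,\omega_0^2 .$$
By Lemma 3.2(c) and compactness, there is $\rho>0$ with the following property. At every point, and for every complex plane $E$ with $m_1(E)\ge1-\rho$,
$$(\psi_1-\psi_0)\,\omega_0^2|_E\le d\eta|_E+\delta\,\omega_0^2|_E .$$

Choose a smooth $G:\mathbb R\to[0,1]$ that vanishes on $(-\infty,1-\rho]$ and equals one on $[1-\rho/2,\infty)$. Then $1-G(m_1)\le\frac2\rho(1-m_1)$. Also $(1-m_1)\,\omega_0^2=(\omega_0-\beta_1)\wedge\omega_0$ on $E$. Write $\psi_1=G(m_1)\psi_1+(1-G(m_1))\psi_1$. On every complex plane we obtain
$$\psi_1\,\omega_0^2\le G(m_1)\,d\eta+(\psi_0+\delta)\,\omega_0^2+\tfrac2\rho\,\psi_1(\omega_0-\beta_1)\wedge\omega_0 .$$

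Let $Y\subset B_4$ be an analytic surface, and integrate this inequality over $Y\cap B_3$. By Theorem 4.1, the first term on the right contributes at most
$$C\,V^{3/4}D^{1/4}\le\delta V+C^4\delta^{-3}D .$$
Since $\omega_0^2$ and $\Omega$ are nonnegative on $Y$, we have $V\le\int_Y\chi\omega_0^2$ and $D\le\int_Y\chi\Omega$. It follows that $\int_Y\phi\ge0$, where
$$\phi:=(\psi_0-\psi_1+2\delta\chi)\,\omega_0^2+\tfrac2\rho\,\psi_1(\omega_0-\beta_1)\wedge\omega_0+C^4\delta^{-3}\chi\,\Omega .$$
Thus $\phi$ is a barrier.

It remains to evaluate $T$ on $\phi$. We have $\psi_0T=0$, $\psi_1T=\psi_1\Theta_0$ and $T\wedge\Omega=0$. The form $\omega_0-\beta_1$ vanishes on $E(0)$. Therefore
$$\int T\wedge\phi=2\delta\int\chi\,T\wedge\omega_0^2-\int\psi_1\,\Theta_0\wedge\omega_0^2,$$
which is negative by (5.5). $\square$

### 5.3. Arbitrary bidimension

**Theorem 5.6.** *Let $2\le p\le n-2$. On $B_1\subset\mathbb C^n$ there exist a smooth, closed, strongly positive $(q,q)$-form $T$ and a barrier $\Phi$ of bidegree $(p,p)$ such that $\int T\wedge\Phi<0$.*

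*Proof.* After a dilation, it suffices to work on $B_5$. Put $N=q+2\ge4$, and write $\mathbb C^n=\mathbb C^N\times\mathbb C^{p-2}$ with coordinates $(x,t)$. Pull back the form (5.2) to $\mathbb C^n$. If $p=2$, take $\Phi=\phi$. Otherwise, set
$$\Phi=\phi\wedge\nu,\qquad \nu=g(t)\,(dd^c|t|^2)^{p-2},$$
where $g\ge0$ is a nonzero smooth function with compact support in $\{|t|<1\}$. Then $\Phi$ has compact support in $B_5$, and $\int T\wedge\Phi<0$ by Fubini's theorem.

Let $Y\subset B_5$ be an irreducible analytic subset of dimension $p$. If $t|_Y$ has generic rank less than $p-2$, then $\Phi$ vanishes on $Y$. Otherwise, let $Y'\subsetneq Y$ be the analytic subset consisting of the singular points of $Y$ and the critical points of $t|_Y$. Integration along the fibres $Y_t$ gives
$$\int_Y\Phi=\int_{\mathbb C^{p-2}}\Big(\int_{Y_t\setminus Y'}\phi\Big)\,\nu .$$
For $|t|<1$, the irreducible components of $Y_t\cap B_4$ that are not contained in $Y'$ have dimension two. Their union is an analytic surface in $B_4\subset\mathbb C^N$, and it meets $Y'$ in a null set. So the inner integral is nonnegative by Proposition 5.4. Hence $\Phi$ is a barrier. $\square$

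## 6. Failure of approximation

We can now state the main result.

**Theorem 6.1.** *Let $(X,\omega)$ be a Kähler manifold of dimension $n$. Let $2\le p\le n-2$ and $q=n-p$.*

(a) *For every nonempty open $U\subset X$, there is a smooth, closed, strictly strongly positive $(q,q)$-form on $X$ that is not approximable on $U$. It differs from $\omega^q$ by $dd^c$ of a smooth form with compact support in $U$.*

(b) *Suppose $X$ is compact. Let $\mathcal C$ be the compact convex set of closed, strongly positive currents cohomologous to $\omega^q$, with the weak topology. The currents that are approximable on some nonempty open set form a meagre subset of $\mathcal C$.*

### 6.1. Comparison with the toric examples

If $X$ is projective, take $\omega$ to represent a hyperplane class. The form in (a) is then cohomologous to a complete intersection. If $X$ is Stein, take $\omega$ exact, so that the form is exact. In both cases the cohomological hypothesis in Demailly's question holds.

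The answer to that question is therefore negative on every projective or Stein manifold, in every bidimension $(p,p)$ with $2\le p\le n-2$. This is the range treated on particular toric varieties in [BH, AB]. Here the approximating cycles need only be defined on one coordinate ball, and no assumption is made on their classes. The theorem concerns positivity of the coefficients and has no bearing on the Hodge conjecture itself.

### 6.2. Proof of Theorem 6.1

Let $T$ and $\Phi$ be given by Theorem 5.6. Choose $0<a<b<1$ with $\operatorname{supp}\Phi\subset B_a$.

*Extension to $\mathbb C^n$.* By the $dd^c$-lemma on a ball, $T$ is $dd^c$ of a smooth real form. Multiplying that form by a cutoff, we obtain a smooth real $(q-1,q-1)$-form $S$, compactly supported in $B_1$, with $dd^cS=T$ on $B_b$.

Let $F$ be a smooth convex nondecreasing function that is constant for $s\le\log(1+a^2)$ and equals $s$ for $s\ge\log(1+b^2)$. Set
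$$u=F\big(\log(1+|x|^2)\big),\qquad\theta=dd^cu .$$
Then $\theta$ is semipositive, vanishes on $B_a$, and is positive definite for $|x|\ge b$. For a sufficiently small $\epsilon>0$,
$$\theta^q+\epsilon\,dd^cS\ge0\quad\text{on }\mathbb C^n. \tag{6.2}$$
Indeed, both terms are strongly positive on $B_b$. The first is strictly strongly positive on the compact shell $b\le|x|\le1$, and the second vanishes outside $B_1$.

*Transplanting to $X$.* Fix $x_0\in U$, and identify a neighbourhood of $x_0$ in $U$ with $B_3$, centred at $x_0$. Choose $\chi_1\in C_c^\infty(B_2)$ equal to one near $\overline B_1$. For $0<r<1$, put
$$\mu_r(x)=x/r,\qquad u_r=u\circ\mu_r+\log r^2 .$$
For $|x|\ge r$ we have $u_r=\log(r^2+|x|^2)$. Thus $u_r$ is plurisubharmonic, and is bounded in $C^2$ on $1\le|x|\le2$ uniformly in $r$. So there is $c>0$, independent of $r$, such that
$$\omega_r:=\omega+c\,dd^c(\chi_1u_r)\ge\tfrac12\omega\quad\text{on }X .$$

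Define
$$T_r:=\omega_r^q+\epsilon c^q\,dd^c(\mu_r^*S),\qquad\Phi_r:=\mu_r^*\Phi .$$
The form $T_r$ is smooth and closed, and it differs from $\omega^q$ by $dd^c$ of a form compactly supported in $U$. Outside $B_1$ we have $T_r=\omega_r^q\ge2^{-q}\omega^q$. On $B_1$ we have $\omega_r=\omega+c\,\mu_r^*\theta$, and (6.2) gives
$$T_r\ge\omega^q+c^q\mu_r^*(\theta^q+\epsilon\,dd^cS)\ge\omega^q .$$
Hence $T_r$ is strictly strongly positive.

*Proof of (a).* The form $\Phi_r$ is a barrier on $B_r$, and so on $U$. On its support, $T_r=\omega^q+\epsilon c^q\mu_r^*T$. Its coefficients are $O(r^{-2p})$, and $B_r$ has volume $O(r^{2n})$. Therefore
$$\int_XT_r\wedge\Phi_r=\epsilon c^q\int T\wedge\Phi+O(r^{2q}). \tag{6.3}$$
This is negative for small $r$, which proves (a).

*Proof of (b).* Fix a nonempty open set $U$. The currents approximable on $U$ form a closed subset $\mathcal A_U\subset\mathcal C$. We show that $\mathcal A_U$ has empty interior.

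Let $R\in\mathcal C$. By the differentiation theorem for Radon measures, there is a point $x_0\in U$ at which the mass of $R$ in balls of radius $r$ is $O(r^{2n})$. Carry out the construction above at $x_0$. Then $\int R\wedge\Phi_r=O(r^{2q})$.

Given $0<\tau<1$, equation (6.3) shows that
$$R_\tau:=(1-\tau)R+\tau T_r\in\mathcal C$$
is negative on $\Phi_r$ for some $r=r(\tau)$. Thus $R_\tau\notin\mathcal A_U$. All elements of $\mathcal C$ have the same mass, so $R_\tau\to R$ as $\tau\to0$. This shows that $\mathcal A_U$ is nowhere dense. Taking the union over a countable base of open sets proves (b). $\square$

**Corollary 6.4.** *Let $X$ be a compact Kähler manifold, for example $\mathbb P^n$, and let $2\le p\le n-2$. Some extremal ray of the cone of closed, strongly positive currents of bidimension $(p,p)$ is not approximable.*

*Proof.* The currents of mass one form a compact convex base of the cone. By (6.3), evaluation on the barrier $\Phi_r$ is negative somewhere on this base when $r$ is small. By the Krein–Milman theorem, it is negative at an extreme point. $\square$
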